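\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{subsection}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{specthm}{Theorem}
\renewcommand{\thespecthm}{\Alph{specthm}}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fx}{F^\times}
\newcommand{\EE}{\mathbf{E}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\pos}{pos}

\begin{document}

\title[Zero-cycles and groups of type $E_6$ and $E_8$]{Zero-cycles of degree one and groups of type $E_6$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

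\subjclass[2020]{Primary 20G41; Secondary 11E72, 16K20, 17C40}

\begin{abstract}
Serre has asked whether a torsor with a zero-cycle of degree one must be trivial. Over fields of characteristic zero, we prove this for every $E_8$-torsor that can be split by extracting square, cube and fifth roots. Such a torsor is trivial as soon as its Rost and Semenov invariants vanish. We also prove that a projective homogeneous variety of inner type $E_6$ with a zero-cycle of degree one has a rational point, and that two division algebras of degree $3$ with a common splitting field of degree not divisible by $9$ share a maximal subfield.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A variety over a field $F$ has a \emph{zero-cycle of degree one} if it acquires points over finite extensions of $F$ whose degrees have greatest common divisor $1$. This is the conclusion one reaches by working one prime at a time, for instance with Sylow subgroups or with motives. For a quadric, Springer's theorem turns it into a rational point. For varieties attached to exceptional groups, the passage to a rational point is a separate problem, and it is the subject of this paper. All fields have characteristic zero.

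\subsection{Groups of type $E_8$}
Serre \cite[\S2.4]{Se} asked whether a torsor under a connected linear group that has a zero-cycle of degree one is trivial. For the split simply connected groups of exceptional type other than $E_8$ the answer is yes, because their Rost invariant has trivial kernel \cite{Ga01}. For $E_8$ the question reads: \emph{if a group of type $E_8$ is split by extensions of coprime degrees, is it split?} See \cite{To} and \cite{Ga16} for background.

A group $G$ of type $E_8$ has a Rost invariant $r(G) \in H^3(F,\Q/\Z(2))$. When $r(G)=0$, Semenov \cite{Sem} defines a second invariant $u(G) \in H^5(F,\Z/2)$. It is compatible with field extensions, and it vanishes if and only if $G$ is split by an extension of odd degree.

\begin{specthm} \label{MT.E8}
Let $G$ be a group of type $E_8$ over $F$ that becomes isotropic over a solvable Galois extension of degree $2^a3^b5^c$. The following are equivalent.
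\begin{enumerate}
\item $G$ is split.
\item $G$ is split by finite extensions whose degrees have greatest common divisor $1$.
\item $r(G)=0$ and $u(G)=0$.
\end{enumerate}
\end{specthm}

The hypothesis says that $G$ can be made isotropic by successively adjoining square, cube and fifth roots. It holds whenever $G$ contains a nontrivial torus of dimension at most $3$ or a subgroup of type $D_4$, hence for all groups obtained from Tits's construction. We know of no group that violates it. Whether all groups of type $E_8$ satisfy it is a form of a question of Tits, and we do not settle that question. Thus Theorem~\ref{MT.E8} does not answer Serre's question for $E_8$ in full. It reduces that question to fields closed under square, cube and fifth roots.

The earlier results on the kernel of $r$ are local at a prime. They are due to Chernousov at $5$ and $3$ \cite{Ch94,Ch10} and to Semenov at $2$, and together they give (iii)$\Rightarrow$(ii). Garibaldi and Semenov \cite{GS} computed $u$ for the groups from Tits's construction. The plan of descending through cyclic extensions of degree $2$, $3$ and $5$ is that of Gille \cite{Gi01}, who used it over fields of cohomological dimension at most $2$. Here there is no condition on the dimension of $F$.

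\subsection{Groups of type $E_6$ and algebras of degree $3$}
Springer's theorem does not extend to all projective homogeneous varieties \cite{Pa}. The cubic step in the proof of Theorem~\ref{MT.E8} shows that it does extend to inner type $E_6$.

\begin{specthm} \label{MT.E6}
A projective homogeneous variety under a group of inner type $E_6$ that has a zero-cycle of degree one has a rational point.
\end{specthm}

This is well known for groups with trivial Tits class. For the other groups, the motives of these varieties at the prime $3$ were studied in \cite{GPS}. We also obtain a statement in which exceptional groups do not appear.

\begin{specthm} \label{MT.link}
Let $A$ and $B$ be central division $F$-algebras of degree $3$. If they have a common splitting field of finite degree not divisible by $9$, then they have a common maximal subfield.
\end{specthm}

This answers Totaro's question \cite{To} on the degrees of closed points on torsors for the group $\PGL_3\times\PGL_3$.

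\subsection{Albert algebras}
All three theorems depend on the following result.

\begin{specthm} \label{MT.Alb}
Let $J$ and $J'$ be Albert algebras over $F$ with $f_3(J)=f_3(J')=0$ and $g_3(J)=g_3(J')$. Every isomorphism between cubic \'etale subalgebras of $J$ and $J'$ extends to an isomorphism $J\to J'$.
\end{specthm}

Rost \cite{Ro} showed that $J$ and $J'$ become isomorphic over an extension of degree prime to $3$. That they are isomorphic over $F$ is the main statement of the preprint \cite{CLP}, so we claim no priority for Theorem~\ref{MT.Alb}. We give a complete proof that uses neither source. It starts from the weak Skolem--Noether theorem of Garibaldi and Petersson \cite{GP}, and it adapts to cubic forms the arguments of Cassels--Pfister and of Springer.

\subsection{Conventions}
For Jordan algebras we use the notation of \cite{GP}. Thus $N$, $T$ and $\sharp$ are the norm, trace and adjoint, $\times$ is the bilinearized adjoint, and $J(A,\lambda)$ is a first Tits construction. We write $\Inv(J)$ for the group of isometries of $N$, $\EE_8$ for the split group of type $E_8$, ${}_\xi G$ for a twist of $G$, and $\bar F$ for an algebraic closure of $F$. Simple roots are numbered as in Bourbaki.

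\section{Albert algebras}

This section collects the facts about cubic \'etale subalgebras that enter the proof of Theorem~\ref{MT.Alb}.

\subsection{Invariants} \label{ss.INV}
We call an Albert algebra $J$ a \emph{first construction} if $f_3(J)=0$. We use the following known results.
\begin{itemize}
\item[(a)] $J$ is a division algebra if and only if $g_3(J)\neq0$ \cite[40.8]{KMRT}. Hence it remains one over extensions of degree prime to $3$.
\item[(b)] The first constructions are the algebras $J(A,\lambda)$, and $g_3(J(A,\lambda))=[A]\cup(\lambda)$ \cite[\S40]{KMRT}. Each of them is split or division, and is isomorphic to all its isotopes \cite[Cor.~4.2, 4.9]{PR}.
\item[(c)] If $J$ and $J'$ have the same invariants $f_3$ and $g_3$, then every isomorphism between absolutely simple subalgebras of $J$ and $J'$ of degree $3$ and dimension $9$ extends to an isomorphism $J\to J'$. This combines \cite{PST} with \cite[40.15]{KMRT}. For subalgebras of the form $A^+$, use \cite[12.2]{MS} in place of \cite{PST}.
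\end{itemize}

\subsection{The Springer form}
Let $E\subseteq J$ be a cubic \'etale subalgebra and $M$ its orthogonal complement for $T$. Over $\bar F$ we identify $J$ with $\Her_3(C)$ and $E$ with the span of the diagonal idempotents $e_1,e_2,e_3$. Then $M$ is the sum of the off-diagonal spaces $M_1,M_2,M_3$, and each $M_i$ carries a copy $q_i$ of the octonion norm. For $v=v_1+v_2+v_3\in M$ put $q(v):=\sum q_i(v_i)e_i$. The map $q\colon M\to E$ is defined over $F$. With $\{i,j,l\}=\{1,2,3\}$ and $\lambda=\sum\lambda_ie_i$, we have
\begin{align}
(\lambda+v)^\sharp&=\sum_i\big(\lambda_j\lambda_l-q_i(v_i)\big)e_i+\sum_i(v_j\times v_l-\lambda_iv_i), \label{ADJ}\\
N(\lambda+v)&=N(\lambda)-T(\lambda,q(v))+N(v). \label{NORM}
\end{align}
We call $(q(v),N(v))\in E\times F$ the \emph{value} of $v$. When $E$ is also embedded in $J'$, we write $M'$, $q'$, $N'$ for the corresponding objects. An \emph{$E$-isomorphism} is an isomorphism $J\to J'$ that is compatible with the two embeddings.

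\begin{lem} \label{l.VAL}
Suppose that $J$ and $J'$ have the same invariants $f_3$ and $g_3$, and that $v\in M$ and $v'\in M'$ have the same value $(a,n)$. If $n^2\neq4N(a)$, there is an $E$-isomorphism $J\to J'$. The inequality holds whenever $J$ is a division algebra and $v\ne0$.
\end{lem}

\begin{proof}
Put $v_i^*:=v_j\times v_l\in M_i$. The identities $n_C(xy)=n_C(x)n_C(y)$ and $\bar x(xy)=n_C(x)y$ of $C$, with their linearizations, give
\begin{gather*}
q_i(v_i)=a_i,\qquad q_i(v_i,v_i^*)=n,\qquad q_i(v_i^*)=a_ja_l,\\
v_j\times v_l^*=a_jv_i,\qquad v_j^*\times v_l^*=nv_i-a_iv_i^*.
\end{gather*}
The Gram determinant of $v_i,v_i^*$ is $4N(a)-n^2\neq0$. By \eqref{ADJ}, the nine elements $e_i,v_i,v_i^*$ are therefore a basis of a subalgebra whose structure constants depend only on $(a,n)$. Its three off-diagonal Peirce spaces are nondegenerate planes, so it is isomorphic to $\Mat_3(\bar F)^+$. The Galois group permutes the basis through its action on the indices. Hence the subalgebra, and its isomorphism with the one built from $v'$, are defined over $F$. Now apply \ref{ss.INV}(c).

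If $J$ is a division algebra and $v\neq 0$, then $n\ne0$. If $n^2=4N(a)$, then $\lambda:=\frac n2a^{-1}$ gives $N(\lambda+v)=\frac n2-\frac{3n}2+n=0$, which is impossible.
\end{proof}

\begin{lem} \label{l.ISO}
If $J$ is a first construction, some $v\in M$ has value $(0,b)$ with $b\neq0$.
\end{lem}

\begin{proof}
Over the field of definition $F_i$ of $e_i$, the algebra $J$ is split. So $\Inv(J)(F_i)$ is transitive on the lines $F_ie$ with $e^\sharp=0$. It follows that the quadratic form
\[
\lambda+v\longmapsto T\big(e_i,(\lambda+v)^\sharp\big)=\lambda_j\lambda_l-q_i(v_i)
\]
is similar to the one attached to a diagonal idempotent of the split algebra. Modulo its radical it is thus hyperbolic of dimension $10$, and so $q_i$ is isotropic over $F_i$. The cone $q=0$ is therefore a rational $F$-variety. The norm does not vanish identically on it: over $\bar F$, let all three components of $v$ be the same idempotent $\ne 0,1$ of $C$.
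\end{proof}

\begin{lem} \label{l.SN}
Any two embeddings $i,i'$ of $E$ into a first construction $J$ are conjugate under $\Aut(J)(F)$.
\end{lem}

\begin{proof}
By \cite[Th.~B]{GP}, there are $w\in E$ of norm $1$ and a norm similarity $\psi$ of $J$ such that $\psi(i(\lambda))=i'(\lambda w)$ for all $\lambda\in E$. In particular $\psi$ preserves $N$. Choose $v$ for the embedding $i$ as in Lemma~\ref{l.ISO}. Then
\[
N\big(i'(\lambda w)+\psi(v)\big)=N(\lambda)+b .
\]
The terms of degree $2$ in $\lambda$ show that $\psi(v)$ is orthogonal to $i'(E)$. The terms of lower degree show that its value is $(0,b)$. Lemma~\ref{l.VAL} applies.
\end{proof}

\section{Descent: proof of Theorem \ref{MT.Alb}}

We regard a single algebra $E$ as embedded in both $J$ and $J'$. If $g_3(J)=0$, both algebras are split and Theorem~\ref{MT.Alb} is Lemma~\ref{l.SN}. For the rest of this section, $J$ and $J'$ are therefore division algebras, and $E=F[x]$ is a field.

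\subsection{Plane sections of the norm}
The first lemma is known; compare \cite{Th}.

\begin{lem} \label{l.EMB}
A cubic field extension $R/F$ that splits $J'$ embeds in $J'$.
\end{lem}

\begin{proof}
Pick $0\neq z\in J'_R$ with $z^\sharp=0$, and let $z_1,z_2,z_3$ be its conjugates. The nonzero linear map $\iota\colon R\to J'$, $\lambda\mapsto\sum\lambda_iz_i$, satisfies $N'(\iota(\lambda))=N_R(\lambda)N'(\iota(1))$. Hence $\iota(1)$ is invertible. In the isotope with unit $\iota(1)$, each $\iota(\lambda)$ has the characteristic polynomial of $\lambda$. This isotope is isomorphic to $J'$ by \ref{ss.INV}(b).
\end{proof}

\begin{prop} \label{p.CP}
For every $y\in J$ there is $y'\in J'$ such that $N'(\lambda+y')=N(\lambda+y)$ for all $\lambda\in F+Fx$.
\end{prop}

\begin{proof}
The element $tx+y$ generates a cubic subfield of $J_{F(t)}$. This field splits $J$, hence $J'$. By Lemma~\ref{l.EMB}, some $z\in J'_{F(t)}$ has the same characteristic polynomial as $tx+y$.

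Let $\mathfrak p$ be a closed point of $\PP^1$, with completed local ring $O$ and fraction field $\hat F$. Put $z_{\mathfrak p}:=z$ if $\mathfrak p\neq\infty$, and $z_\infty:=z/t$. The characteristic polynomial of $z_{\mathfrak p}$ is separable and has coefficients in $O$. We claim that $z_{\mathfrak p}\in g_{\mathfrak p}(J'\otimes O)$ for some $g_{\mathfrak p}\in\Aut(J')(\hat F)$. If $J'$ is a division algebra over the residue field, then primitive vectors of $J'\otimes O$ have unit norm, and $g_{\mathfrak p}=1$ works. Otherwise $J'\otimes O$ is split, so it contains $\Mat_3(O)^+$. By Lemma~\ref{l.SN}, $z_{\mathfrak p}$ is then conjugate to a companion matrix in $\Mat_3(O)$. This proves the claim, and we take $g_{\mathfrak p}=1$ for almost all $\mathfrak p$.

The lattices $g_{\mathfrak p}(J'\otimes O)$ define a vector bundle $\mathcal J$ on $\PP^1$, which is self-dual by means of the trace form. The norm of a nonzero global section is a nonzero constant, so such a section vanishes nowhere. Hence $\mathcal J$ has no summand $\mathcal O(k)$ with $k>0$, and by self-duality $\mathcal J$ is trivial. Its global sections form an Albert $F$-algebra $J''$. Evaluation at a rational point with $g_{\mathfrak p}=1$ shows that $J''\cong J'$.

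As a section of $\mathcal J$, the element $z$ has at most a simple pole at $\infty$ and no other pole. So $z=tx''+y''$ with $x'',y''\in J''$, and $x''$ has the characteristic polynomial of $x$. By Lemma~\ref{l.SN}, some isomorphism $J''\to J'$ sends $x''$ to $x$. Let $y'$ be the image of $y''$.
\end{proof}

\subsection{Extensions of degree prime to $3$}

\begin{prop} \label{p.ROST}
There is an $E$-isomorphism $J\to J'$ over some extension of $F$ of degree prime to $3$.
\end{prop}

\begin{proof}
Let $v\in M$ have value $(0,b)$ with $b\neq0$. By Lemma~\ref{l.VAL}, it suffices to find an element of $M'$ with this value over such an extension.

Apply Prop.~\ref{p.CP} over $F(s)$ to $y=sx^2+v$, and write $y'=\ell+v'$ with $\ell\in E_{F(s)}$ and $v'\in M'_{F(s)}$. Expand both sides by \eqref{NORM}. The elements $\lambda^\sharp$ with $\lambda\in F+Fx$ span $E$, so the terms of degree $2$ in $\lambda$ give $\ell=sx^2$. Define $m\in E$ by $T(m)=T(x,m)=0$ and $T(x^2,m)=1$. The remaining terms give
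\[
q'(v')=\kappa m,\qquad N'(v')=b+s\kappa
\]
for some $\kappa\in F(s)$. Write $v'=z/d$, where $z\in M'[s]$ and $d\in F[s]$ have no common factor. Then $k:=\kappa d^2$ is a polynomial, and
\[
q'(z)=km,\qquad N'(z)-bd^3=skd .
\]
Modulo an irreducible factor of $d$, the vector $z$ is a nontrivial zero of $N'$. So every such factor has degree divisible by $3$.

Let $e:=\max(\deg z,\deg d)$, and let $z_e,d_e$ be the coefficients of $s^e$. Suppose $N'(z_e)=bd_e^3$. Then $z_e$ and $d_e$ are both nonzero and $\deg k<2e$, so $z_e/d_e$ has value $(0,b)$ over $F$. Otherwise $skd$ has degree $3e$, so $\deg k\equiv2\pmod 3$. Then $k$ has an irreducible factor of degree prime to $3$. This factor does not divide $d$, and modulo it $z/d$ has value $(0,b)$.
\end{proof}

\subsection{Proof of Theorem \ref{MT.Alb}}
Among the extensions of degree prime to $3$ over which there is an $E$-isomorphism $\phi$, choose one of least degree $n$. Write it as $K=F(\tau)$, and let $p\in F[t]$ be the minimal polynomial of $\tau$. Suppose $n>1$.

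We first find a nonzero pair $(v,v')\in M[t]\oplus M'[t]$ of degree at most $n/2$ with
\begin{equation} \label{PAIR}
q(v)=q'(v')\qquad\text{and}\qquad p\ \text{ divides }\ N(v)-N'(v').
\end{equation}
Let $\Sigma_d$ be the $F$-space of pairs of degree at most $d$ such that $v'(\tau)=\phi(v(\tau))$. Then
\[
\dim\Sigma_d\geq48(d+1)-24n .
\]
For a pair in $\Sigma_d$, both $q(v)-q'(v')$ and $N(v)-N'(v')$ are divisible by $p$. Hence every pair in $\Sigma_d$ satisfies \eqref{PAIR} when $2d<n$. If $n$ is odd, we take $d=(n-1)/2$ and are done. If $n$ is even, we are done unless $\Sigma_{n/2-1}=0$. In that case the coefficient of $t^{n/2}$ defines an injection $\Sigma_{n/2}\to M\oplus M'$, which is bijective by the dimension count. By Lemma~\ref{l.ISO} we may choose a pair with leading coefficient $(v_0,0)$, where $v_0\ne0$ and $q(v_0)=0$. Then $q(v)-q'(v')$ again has degree less than $n$, and \eqref{PAIR} holds.

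Now take a nonzero solution of \eqref{PAIR} of least degree $d\le n/2$. It is divisible by no irreducible polynomial, since such a polynomial would be prime to $p$ and could be cancelled. If $N(v)-N'(v')$ has degree less than $3d$, the coefficients of $t^d$ in $v$ and $v'$ have the same value. They are then both nonzero, and Lemma~\ref{l.VAL} gives an $E$-isomorphism over $F$, contrary to $n>1$.

So $N(v)-N'(v')=ph$ with $\deg h=3d-n$. This number is prime to $3$ and at most $n/2$. Let $K'$ be the residue field of an irreducible factor of $h$ of degree prime to $3$. Over $K'$ both algebras are division algebras, and the reductions of $v$ and $v'$ are nonzero and have the same value. Lemma~\ref{l.VAL} gives an $E$-isomorphism over $K'$. As $[K':F]\le n/2$, this contradicts the choice of $n$. \qed

\section{Groups of type $E_6$: proof of Theorem \ref{MT.E6}}

\subsection{The Rost invariant} \label{ss.ROST}
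For $G$ absolutely simple and simply connected, let $r=r_G$ denote the Rost invariant on $H^1(F,G)$. We need the following properties; see \cite{GMS} and \cite[\S31]{KMRT} where no other source is given.
\begin{itemize}
\item[(a)] If $H\subseteq G$ is a simple subsystem subgroup spanned by long roots, then $r_G$ restricts to $r_H$. On a product of such subgroups it restricts to the sum.
\item[(b)] The twisting bijection $H^1(F,{}_\xi G)\to H^1(F,G)$ shifts the invariant by $r(\xi)$ \cite[Lemme~7]{Gi00}.
\item[(c)] For $\SL_1(A)$ with $A$ of degree $3$, we have $r(\lambda)=\pm[A]\cup(\lambda)$. For $A$ of any prime degree, $r$ has trivial kernel \cite[12.2]{MS}.
\item[(d)] For the split group of type $F_4$, we have $r(J)=f_3(J)\pm g_3(J)$.
\item[(e)] For $G$ split and simply laced of rank at most $7$, $r$ has trivial kernel \cite{Ga01}.
\item[(f)] For $G$ of inner type $E_6$ with Tits class $[A]$, the classes coming from the center have invariant in $[A]\cup\Fx$ \cite{GQ}.
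\end{itemize}

Let $A$ be a division algebra of degree $3$. By \cite{Ti}, there is a unique isotropic simply connected group $G_A$ of inner type $E_6$ with Tits class $\pm[A]$. Its circled vertices are $2$ and $4$, and its anisotropic kernel is $\SL_1(A)\times\SL_1(A)$. Every simply connected group of inner type $E_6$ with this Tits class is ${}_\xi G_A$ for some $\xi\in H^1(F,G_A)$.

\subsection{A model} \label{ss.MODEL}
Let $B$ be a central simple algebra of degree $3$, and let $E$ be a cubic subfield of both $A$ and $B$. The algebra $J_0:=J(B,1)=B\oplus B\oplus B$ is split. There is a homomorphism
\begin{gather*}
\rho\colon\SL_1(B)^3\to\Inv(J_0),\\
\rho(g_1,g_2,g_3)(b_0,b_1,b_2)=(g_1b_0g_2^{-1},\,g_2b_1g_3^{-1},\,g_3b_2g_1^{-1}).
\end{gather*}
Let $D\subseteq\Aut(J_0)$ be the subgroup, of type $D_4$, that fixes $E$ pointwise. The set $H^1(F,D)$ classifies Albert algebras containing $E$, up to $E$-isomorphism. The group $D$ is isotropic. Indeed, by Lemma~\ref{l.SN} we may compute it in $J(\Mat_3(F),1)$, where it contains $\rho(1,1,\SL_3)$.

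Let $S$ be the norm-one torus of $E$. It acts on $J_0$ by $s\mapsto U_s=\rho(s,s^{-1},1)$. This action commutes with $D$ and maps $\mu_3\subseteq S$ onto the center of $\Inv(J_0)$. We have $S/\mu_3=R_{E/F}(\Gm)/\Gm$, so $H^1(F,S/\mu_3)=\Br(E/F)$. Twist $\Inv(J_0)$ by a cocycle in $S/\mu_3$ with class $[A]$, and call the result $G(A,B)$. This group has Tits class $\pm[A]$. It still contains $D\cdot U_S$, so it is isotropic, and
\[
G(A,B)\cong G_A .
\]
After the twist, the three factors in the source of $\rho$ belong to algebras with Brauer classes $[B]+[A]$, $[B]-[A]$ and $[B]$.

\begin{prop} \label{p.E6}
For $\xi\in H^1(F,G_A)$, the group ${}_\xi G_A$ is isotropic if and only if $r(\xi)\in[A]\cup\Fx$.
\end{prop}

\begin{proof}
Suppose ${}_\xi G_A$ is isotropic. Then it has a parabolic subgroup of type $\{2,4\}$, so $\xi$ comes from the corresponding Levi subgroup of $G_A$. By Hilbert's Theorem 90 it comes from the derived group $\SL_1(A)\times\SL_1(A)$. Thus $r(\xi)\in[A]\cup\Fx$.

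Conversely, suppose $r(\xi)\in[A]\cup\Fx$. Choose a cubic subfield $E\subseteq A$ and identify $G_A$ with $G(A,A)$. Over $E$ this group is split and $r(\xi)$ vanishes, so $\xi_E$ is trivial by \ref{ss.ROST}(e).

Let $Y$ be the $16$-dimensional projective homogeneous $G_A$-variety that is obtained by twisting the variety of lines in $J_0$ on which $\sharp$ vanishes. The lines through $e_1,e_2,e_3$ define an $F$-point of $R_{E/F}(Y_E)$. Its stabilizer is $D\cdot U_S$, of dimension $30$, so its orbit is open. Since $\xi_E$ is trivial, the twist of $R_{E/F}(Y_E)$ by $\xi$ is a rational variety. Hence its open orbit has an $F$-point, and $\xi$ comes from $H^1(F,D\cdot U_S)$.

The action on $E$ identifies $(D\cdot U_S)/D$ with $S$. The center $\mu_3$ of $G_A$ induces a surjection
\[
H^1(F,\mu_3)\to H^1(F,S)=\Fx/N(E^\times).
\]
Multiplying $\xi$ by a central class changes neither ${}_\xi G_A$ nor, by \ref{ss.ROST}(b) and (f), the hypothesis. We may therefore assume that $\xi$ comes from $H^1(F,D)$.

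Let $J\supseteq E$ be the corresponding Albert algebra. Compute $r_D(\xi)$ both in $G_A$ and in $\Aut(J_0)$. This gives $f_3(J)=0$ and $g_3(J)=[A]\cup(\lambda)$ for some $\lambda\in\Fx$. By Theorem~\ref{MT.Alb}, $J$ is $E$-isomorphic to $J(A,\lambda)$. So $\xi$ is represented by a cocycle with values in $\rho(1,1,\mu_3)$, and such a cocycle centralizes the image of $\rho$. The factor with Brauer class $[A]-[A]$ therefore gives a split $\SL_3$ inside ${}_\xi G_A$.
\end{proof}

\subsection{Proof of Theorem \ref{MT.E6}}
Let $X$ be the variety and $G$ the group. We may assume that $X$ is not a point and that $G$ is simply connected.

Suppose the Tits class is trivial, so that $G=\Inv(J)$ for an Albert algebra $J$. According to its type, $X$ has a point over an extension if and only if either $g_3(J)$, or both $f_3(J)$ and $g_3(J)$, vanish there. Restriction and corestriction finish this case.

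Otherwise, $G$ is isotropic with nontrivial Tits class over an extension of degree prime to $3$. By \cite{Ti}, the Tits class is then that of a division algebra $A$ of degree $3$, and the type of $X$ is contained in $\{2,4\}$. Write $G={}_\xi G_A$. Over the residue field $K$ of any closed point of $X$, the vertices $2$ and $4$ are both circled. The first paragraph of the proof of Prop.~\ref{p.E6} gives $r(\xi)_K\in[A]\cup K^\times$, whether or not $K$ splits $A$. Taking corestrictions along the zero-cycle yields $r(\xi)\in[A]\cup\Fx$. So $G\cong G_A$ and $X(F)\neq\emptyset$. \qed

\section{Common subfields: proof of Theorem \ref{MT.link}}

\subsection{Root elements}
Let $H$ be the image of $\rho\colon \SL_3^3\to\Inv(J(\Mat_3(F),1))$ in the adjoint group. It is the quotient of $\SL_3^3$ by the group of central triples with product $1$. Under $H$,
\[
\mathfrak e_6=\mathfrak{sl}(V_1)\oplus\mathfrak{sl}(V_2)\oplus\mathfrak{sl}(V_3)\oplus(V_1\otimes V_2\otimes V_3)\oplus(V_1\otimes V_2\otimes V_3)^* .
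\]
Let $\mathcal O\subseteq\mathfrak e_6$ be the orbit of root elements. It is irreducible of dimension $22$.

\begin{lem} \label{l.ROOT}
The components of $x\in\mathcal O$ in the three summands $\mathfrak{sl}(V_k)$ have the same characteristic polynomial. It is separable on a dense open subset of $\mathcal O$.
\end{lem}

\begin{proof}
We work over $\bar F$. Let $\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the standard basis of each $V_k$. The three root vectors $\varepsilon_i\otimes\varepsilon_i\otimes\varepsilon_i$ generate a subsystem subalgebra $\mathfrak s\cong\mathfrak{sl}_3$. Its Cartan subalgebra consists of the triples $(h,h,h)$ with $h$ diagonal. Let $U\subseteq\mathcal O$ be the $4$-dimensional set of root elements of $\mathfrak s$ for which $h$ has distinct eigenvalues. An element of $H$ that carries one point of $U$ to another normalizes the diagonal torus. So the fibers of $H\times U\to\mathcal O$ have dimension at most $6$, and the image has dimension at least $24+4-6=22$. Both assertions hold on this dense image.
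\end{proof}

\subsection{Proof of Theorem \ref{MT.link}}
Let $K$ be the given splitting field, and let $F'$ be the fixed field of a Sylow $3$-subgroup in its Galois closure. Then $[F':F]$ is prime to $3$. The factors of $K\otimes F'$ have $3$-power degree over $F'$, none has degree $1$, and the degrees add up to $[K:F]$. So one of them is cubic, and it is a common subfield of $A_{F'}$ and $B_{F'}$. In particular, there are $F$-algebras $B_1,B_2,B_3$ of degree $3$ with classes $[B]+[A]$, $[B]-[A]$ and $[B]$.

Consider the central extension
\[
1\to\mu_3\to H\to\PGL_3^3\to1 .
\]
The three classes add up to $0$, so $(B_1,B_2,B_3)$ lifts to some $\eta\in H^1(F,H)$. Over any extension of $F$, the lifts are the classes $c\cdot\eta$ with $c\in H^1(-,\mu_3)$. Let $G_c$ be the simply connected group of type $E_6$ defined by $c\cdot\eta$. Its Tits class is $\pm([B_1]-[B_2])$, so we may write $G_1={}_\xi G_A$. The center of $\SL_1(B_3)\subseteq G_1$ maps isomorphically onto the center of $H$. By \ref{ss.ROST}(a)--(c), it follows that $G_c={}_{\xi_c}G_A$ with
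\[
r(\xi_c)=r(\xi)\pm[B]\cup(c).
\]

Over $F'$, the isotropic group $G(A,B)$ of \ref{ss.MODEL} is one of the groups $G_c$. Prop.~\ref{p.E6} and corestriction therefore show that $[F':F]\,r(\xi)$ lies in $[A]\cup\Fx+[B]\cup\Fx$. On the other hand, an extension of degree dividing $9$ splits $A$ and $B$, hence both $G_A$ and $G_1$. So $9r(\xi)=0$, and $r(\xi)$ itself lies in this subgroup.

We can now choose $c\in\Fx$ with $r(\xi_c)\in[A]\cup\Fx$. By Prop.~\ref{p.E6}, $G_c$ is isotropic, and vertex $2$ is circled. The rational root elements are then dense in the twisted form of $\mathcal O$. Lemma~\ref{l.ROOT} provides elements of $B_1$ and $B_3$ with the same separable characteristic polynomial. The cubic subfield of $B_3\cong B$ obtained in this way splits $B_1$, hence $A$, and so it embeds in $A$. \qed

\section{Groups of type $E_8$ split by quadratic or cubic extensions}

\subsection{Isotropic groups} \label{ss.ISO8}
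Call a group $G$ of type $E_8$ \emph{admissible} if $r(G)=0$ and $u(G)=0$. This property is stable under field extensions. We use two known criteria for being split.
\begin{itemize}
\item[(a)] The anisotropic kernel of a non-split group of type $E_8$ has type $D_4$, $D_6$, $D_7$, $E_6$, $E_7$ or $E_8$ \cite{Ti}. So $G$ is split if the centralizer of some split torus has only factors of type $A$.
\item[(b)] An isotropic group with $r(G)=0$ is split. Indeed, its class comes from the derived group of a proper Levi subgroup of $\EE_8$. All simple factors of that group but at most one are of the form $\SL_n$, and \ref{ss.ROST}(a) and (e) apply.
\end{itemize}

\subsection{Quadratic extensions}
The Chevalley involution $\iota$ normalizes the subsystem subgroup $\SL_9/\mu_3$ of $\EE_8$, and acts on it as the inverse transpose. This gives a homomorphism $\SL_9\rtimes\langle\iota\rangle\to\EE_8$. Hence a quadratic \'etale algebra $K$ and a $K/F$-hermitian form $h$ of rank $9$ and determinant $1$ define a group $G(K,h)$ of type $E_8$, which receives a map from $\SU(h)$ with finite kernel.

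Let $K$ be a field, and let $h_0$ be the sum of $\langle1\rangle$ and four hyperbolic planes. The roots of $E_8$ are the $\epsilon_i-\epsilon_j$ and the $\pm(\epsilon_i+\epsilon_j+\epsilon_k)$. Those that vanish on a maximal split torus of $\SU(h_0)$ form a system of type $4A_1$, so $G(K,h_0)$ is split. Let $q_h$ be the trace form of $h$ and $n_K$ the norm form of $K$. By \ref{ss.ROST}(a) and \cite[31.44]{KMRT},
\begin{equation} \label{ARASON}
r\big(G(K,h)\big)=e_3(q_h\perp-n_K),
\end{equation}
where $e_3$ is the Arason invariant.

\begin{prop} \label{p.TWO}
An admissible group that is split by a quadratic extension is split.
\end{prop}

\begin{proof}
First let $G$ be any anisotropic group of type $E_8$ that is split by $K=F(\sqrt{a_0})$. The intersection of a Borel $K$-subgroup with its conjugate contains a maximal $F$-torus $T$. This torus is anisotropic and split by $K$, so the Galois group of $K/F$ acts on its characters by $-1$. The group $H^1(F,T)$ is killed by $2$, so its elements lift along an isogeny of degree $3$. Therefore $G\cong G(K,h)$ for some $h$, and $h$ is anisotropic.

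Now suppose that $G$ is also admissible. By \ref{ss.ISO8}(b) it suffices to reach a contradiction. By \eqref{ARASON}, $q_h\perp-n_K$ lies in $I^4F$ \cite{OVV}. Its anisotropic part has dimension $16$, $18$ or $20$, and the last two values are excluded by Hoffmann's theorem \cite{Ho}. So the anisotropic part is similar to a $4$-fold Pfister form that is split by $K$. Since $q_h$ determines $h$, we obtain
\[
h\cong\langle1\rangle\perp-a_4\langle\!\langle a_1,a_2,a_3\rangle\!\rangle ,
\]
where $\langle\!\langle a\rangle\!\rangle=\langle1,-a\rangle$.

For arbitrary $a=(a_0,\dots,a_4)$ over any field, let $G(a)$ be the group defined by these formulas. It has trivial Rost invariant by \eqref{ARASON}. Thus $a\mapsto u(G(a))$ is an invariant of $\mu_2^5$ over $\Q$ of degree $5$. If some $a_i$ is a square, then $K$ is split or $h$ is isotropic, so $G(a)$ is split. The invariants of $\mu_2^5$ form a free module over $H^*(\Q,\Z/2)$, with basis the products of distinct $(a_i)$ \cite[Part~I, 16.4]{GMS}. Hence our invariant is either $0$ or $(a_0)\cup\dots\cup(a_4)$. By the first paragraph, the compact real form is $G(-1,\dots,-1)$, and no extension of odd degree splits it. So
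\[
u(G(a))=(a_0)\cup\dots\cup(a_4);
\]
compare the computations in \cite{GS}. As $u(G)=0$, the form $\langle\!\langle a_0,\dots,a_4\rangle\!\rangle$ is hyperbolic \cite{OVV}. Its $18$-dimensional subform $q_h$ is then isotropic, which is a contradiction.
\end{proof}

\subsection{Cubic extensions}

\begin{prop} \label{p.THREE}
An admissible group that is split by a cubic extension is split.
\end{prop}

\begin{proof}
Let $G$ be the group, $L$ the extension, and $X$ the $57$-dimensional variety of lines spanned by root elements. The subsystem subalgebras of type $A_2$ form a variety of dimension $248-86=162$. Each of them is generated by a $9$-dimensional family of triples of such lines. Since $162+9=3\cdot57$, a general triple generates one of these subalgebras. The $F$-points of $R_{L/F}(X_L)$ are dense, so $G$ has a subsystem $F$-subgroup $H$ of type $A_2$. By Prop.~\ref{p.TWO} we may pass to a quadratic extension and assume that $H=\SL_1(A)$. If $A$ is split, then so is $G$ by \ref{ss.ISO8}(b). Assume that $A$ is a division algebra.

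The split group $\EE_8$ contains commuting subgroups $\SL_3$ and $\Inv(J(A,1))$. The latter contains a subsystem subgroup $H_0\cong\SL_1(A)$, by \ref{ss.MODEL}. The centralizer of $H_0$ in $\EE_8$ is simply connected of type $E_6$. The summand $27\otimes3$ of the adjoint representation shows that it is of inner type with Tits class $\pm[A]$. It contains $\SL_3$, so it is $G_A$.

Over $\bar F$, all subsystem subgroups of type $A_2$ are conjugate, and their automorphisms are all induced by elements of $\EE_8$. Hence the isomorphisms $\EE_8\to G$ that extend a fixed $F$-isomorphism $H_0\to H$ form a $G_A$-torsor $\xi$. We have $G={}_\xi\EE_8$ and $r(\xi)=r(G)=0$. By Prop.~\ref{p.E6}, the subgroup ${}_\xi G_A$ of $G$ is isotropic. So $G$ is split by \ref{ss.ISO8}(b).
\end{proof}

\section{Quintic extensions: proof of Theorem \ref{MT.E8}}

The dimension count used for three conjugate root elements is not available for five. Instead we let the generator of the Galois group play the role of the Frobenius map in the reduction method of Deligne and Lusztig \cite[proof of Th.~1.6]{DL}.

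\subsection{Relative positions} \label{ss.POS}
In this subsection and the next, $F$ has no extensions of degree $2$ or $3$, and $L/F$ is cyclic of degree $5$ with generator $\sigma$. We let $G$ be an anisotropic group of type $E_8$ that is split by $L$.

\begin{lem} \label{l.SEMI}
Let $\tau$ generate the Galois group of $L/F$. A $\tau$-semilinear bijection $\phi$ of $L^n$ with $n\le3$ stabilizes a full flag.
\end{lem}

\begin{proof}
It suffices to show that a minimal nonzero $\phi$-stable subspace $V$ is a line. The image $Z$ of $F[\phi^5]$ in the endomorphisms of $V$ is a field. Moreover, $V$ is a simple module over the cyclic $Z$-algebra $(L\otimes Z,\tau,\phi^5)$. If $e\in\{1,5\}$ is the index of this algebra, then $e\,[Z:F]=\dim_LV\le3$. Hence $e=1$ and $Z=F$.
\end{proof}

Let $W$ be the Weyl group, with length function $\ell$. Consider the relative positions $\pos(B,\sigma B)\in W$, where $B$ runs over the Borel $L$-subgroups of $G$. Let $\mathcal W$ be the set of those that have the least possible length.

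\begin{lem} \label{l.SHORT}
Let $w\in\mathcal W$.
\begin{itemize}
\item[(a)] If $s$ is a simple reflection and $\ell(sws)\le\ell(w)$, then $sws\in\mathcal W$.
\item[(b)] There is no $w$-stable standard parabolic subsystem $\Phi_I$ of type $A_1$, $A_2$ or $2A_1$ on whose span $w$ acts, respectively, as $-1$, as a rotation of order $3$, or as a rotation of order $4$.
\end{itemize}
\end{lem}

\begin{proof}
Let $w=\pos(B,\sigma B)$.

(a) We may assume that $sws\ne w$. Then $sw$ or $ws$ is shorter than $w$. The two cases are symmetric, so suppose that $w=sw'$ with $w'$ shorter. Take $B'$ with $\pos(B,B')=s$ and $\pos(B',\sigma B)=w'$. Since $\pos(\sigma B,\sigma B')=s$, the position of $(B',\sigma B')$ is $w'$ or $w's=sws$. Minimality excludes the first.

(b) Suppose that $\Phi_I$ exists. Write $w=w_1w_2$, where $w_1\in W_I$ and $w_2$ preserves the positive roots of $\Phi_I$. Then $w_1\neq1$, so $\ell(w_2)<\ell(w)$. Let $P\supseteq B$ be the parabolic subgroup whose Levi factor has root system $\Phi_I$. The groups $P$ and $\sigma P$ share a Levi subgroup $Q$. For every Borel subgroup $B_Q$ of $Q$,
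\[
\pos\big(B_QR_u(P),\,B_QR_u(\sigma P)\big)=w_2 .
\]
The composite $Q\cong P/R_u(P)\xrightarrow{\sigma}\sigma P/R_u(\sigma P)\cong Q$ induces a $\sigma$-semilinear automorphism $\phi$ of the flag variety of $Q$.

In types $A_1$ and $A_2$, the element $w_2$ fixes the simple roots in $I$. So $\phi$ comes from a semilinear bijection of $L^2$ or $L^3$, and it has a fixed $L$-point by Lemma~\ref{l.SEMI}. In type $2A_1$, $\phi$ exchanges the two factors $\PP^1$. The lemma gives a fixed point $z$ of $\phi^2$ on the first factor, and then $(z,\phi z)$ is fixed by $\phi$.

If $B_Q$ is the fixed point, then $B':=B_QR_u(P)$ satisfies $\pos(B',\sigma B')=w_2$. This contradicts the minimality of $\ell(w)$.
\end{proof}

\subsection{A torus split by $L$}
For $w\in W$, let $\theta\in[0,\pi]$ be least such that $e^{i\theta}$ is an eigenvalue of $w$. Let $V_w$ be the kernel of $w+w^{-1}-2\cos\theta$ in the real reflection representation. A point of $V_w$ is \emph{regular} if it lies only on those root hyperplanes that contain $V_w$. We use the following result of He and Nie \cite[\S1]{HN}: after a sequence of conjugations by simple reflections, none of which increases the length, the closed dominant chamber contains a regular point of $V_w$.

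\begin{prop} \label{p.TORUS}
$G$ has a maximal $F$-torus that is split by $L$.
\end{prop}

\begin{proof}
By Lemma~\ref{l.SHORT}(a) and the result just quoted, there are $w=\pos(B,\sigma B)$ in $\mathcal W$ and a dominant unit vector $v$ that is regular in $V_w$.

The spherical building of $G_L$ is a complete CAT(1) space. The map $\sigma$ acts on it isometrically, and it has no fixed point because $G$ is anisotropic. By comparison with the sphere, a closed curve of length less than $2\pi$ lies in a ball of radius less than $\pi/2$. Such a curve has a unique circumcenter \cite[II.2.7]{BH}. Applying this to the polygon $z,\sigma z,\dots,\sigma^5z=z$, we get
\begin{equation} \label{DISP}
d(z,\sigma z)\geq2\pi/5\qquad\text{for every point $z$.}
\end{equation}
Let $y$ be the point of type $v$ in the chamber of $B$. Then $d(y,\sigma y)$ is the angle between $v$ and $wv$, which is $\theta$. So $\theta\geq2\pi/5$, and every eigenvalue of $w$ has order $2$, $3$, $4$ or $5$.

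By Carter's tables \cite{Ca}, exactly five conjugacy classes have this property. We list them with their characteristic polynomials.
\[
\begin{array}{ccccc}
8A_1&4A_2&2D_4(a_1)&2A_3+2A_1&2A_4\\[2pt]
(t+1)^8&(t^2+t+1)^4&(t^2+1)^4&(t^2+1)^2(t+1)^4&\big(\tfrac{t^5-1}{t-1}\big)^2
\end{array}
\]

In the first three classes, $w$ has order $m=2,3,4$. Every $w$-orbit of roots contains exactly one positive root with negative image. So all elements of the class have length $240/m$, and the whole class lies in $\mathcal W$ by Lemma~\ref{l.SHORT}(a). The orbit of any root spans a parabolic subsystem of type $A_1$, $A_2$ or $2A_1$, respectively. After a conjugation this subsystem is standard, contrary to Lemma~\ref{l.SHORT}(b).

The fourth class is represented by an element of the Weyl group of $D_4+D_4$ that acts as $-1$ on the first factor and has square $-1$ on the second. Thus the roots orthogonal to $V_w$ form a system of type $D_4$ on which $w=-1$. This system is standard because $v$ is dominant and regular. Any simple root in it contradicts Lemma~\ref{l.SHORT}(b).

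So $w$ lies in the class $2A_4$ and $\theta=2\pi/5$. A root orthogonal to $V_w$ would also be orthogonal to the Galois conjugate eigenspaces, hence to everything. Therefore $y$ is an interior point of its chamber. Applying \eqref{DISP} to the midpoints of the sides shows that the polygon $y,\sigma y,\dots,\sigma^5y$ is a closed local geodesic of length $2\pi$. It consists of two geodesics from $y$ to an antipode $y'$. Both begin inside the chamber of $y$, so both lie in the unique apartment that contains $y$ and $y'$. This apartment is then the only one containing the polygon, so it is stable under $\sigma$. The corresponding split maximal torus of $G_L$ is defined over $F$.
\end{proof}

The remaining computation is close to the one in \cite{Ch94}.

\begin{prop} \label{p.FIVE}
$r(G)\neq0$.
\end{prop}

\begin{proof}
Let $T$ be the torus of Prop.~\ref{p.TORUS}. Then $\sigma$ acts on the $E_8$-lattice $\Lambda$ of cocharacters of $T$ through an element $w\in W$ of order $5$ without fixed vectors. Choose roots $\alpha,\beta$ whose classes form a basis of $\Lambda/(1-w)\Lambda\cong(\Z/5)^2$. Each of $\Z[w]\alpha$ and $\Z[w]\beta$ is a root lattice of rank $4$ with an automorphism of order $5$, hence of type $A_4$. Let $T_\alpha,T_\beta\subseteq T$ be the corresponding tori. By Nakayama's lemma, $T_\alpha\times T_\beta\to T$ is an isogeny of degree prime to $5$. All these tori are split by $L$, so the isogeny is bijective on $H^1$.

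Lift $w$ to an element $n\in\EE_8(\Z)$ of order $5$ that normalizes the split torus. Let $G_0\supseteq T$ be the twist of $\EE_8$ by $\sigma\mapsto n$. On the subsystem subgroup $\SL_5$ that belongs to $\beta$, the element $n$ acts through $\PGL_5(\Z)=\SL_5(\Z)$. So this subgroup remains split in $G_0$. The centralizer of its split maximal torus has type $A_4$, and $G_0$ is split by \ref{ss.ISO8}(a).

Now $G$ is the twist of $G_0$ by a class in $H^1(F,T)$, which we write as $\xi_\alpha\xi_\beta$ with factors coming from $T_\alpha$ and $T_\beta$. Since $H^1(F,\SL_5)=1$, the twist $G_1$ of $G_0$ by $\xi_\beta$ is split. In $G_1$, the subsystem subgroup that belongs to $\alpha$ is $\SL_1(A)$ for some algebra $A$ of degree $5$. Then $G={}_{\xi_\alpha}G_1$ and $r(G)=r_{\SL_1(A)}(\xi_\alpha)$. If this were $0$, then $\xi_\alpha$ would be trivial in $H^1(F,\SL_1(A))$ by \ref{ss.ROST}(c), and $G$ would be split.
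\end{proof}

\subsection{Proof of Theorem \ref{MT.E8}}
The implication (i)$\Rightarrow$(ii) is trivial. If (ii) holds, then $r(G)=0$ by restriction and corestriction. One of the degrees is odd, so $u(G)=0$ as well.

Assume (iii). By \ref{ss.ISO8}(b), $G$ is split by the given solvable extension, which is a tower of cyclic extensions of degree $2$, $3$ or $5$. Descending the tower, we see that it suffices to treat a single cyclic extension $L/F$. Degrees $2$ and $3$ are covered by Propositions~\ref{p.TWO} and~\ref{p.THREE}.

Let $L/F$ have degree $5$. Let $F'\subseteq\bar F$ be the union of all towers of cyclic extensions of degree $2$ or $3$ over $F$. Then $F'$ has no extensions of degree $2$ or $3$, and $LF'/F'$ is cyclic of degree $5$. Since $r(G)=0$, Prop.~\ref{p.FIVE} shows that $G_{F'}$ is isotropic, hence split. So $G$ is split by a finite tower of quadratic and cubic extensions, and the two earlier cases show that $G$ is split. \qed

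\subsection{What remains}
For a cyclic splitting field of prime degree at least $7$, Lemma~\ref{l.SHORT} does not shorten an element of the class $2A_4$. One would need a stable subspace for a semilinear map in dimension $5$, and hence a root of a general quintic. Is an admissible group that is split by an arbitrary extension of degree $5$ already split?

\end{document}
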